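# The arctic curve of snakes and non-planar dimers: Airy fluctuations without integrability or monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ensembles of non-colliding lattice paths whose number is proportional to their length. The step law is an arbitrary positive law on a finite interval of integers. The paths may be forbidden to cross or allowed to jump over one another, and they may repel at short range with any strength. This class contains the unweighted pure snake model, a family of non-planar dimer models, and interacting lozenge tilings. For arbitrary boundary conditions we prove that, near a typical curved point of the arctic boundary, the outermost paths converge up to a random affine shift to the Airy line ensemble, with explicit scaling constants. The proof uses no exact formula for the model, no monotone coupling and no small coupling constant. We compare the paths, scale by scale, with a classical chain, for which we find a monotonicity formula.

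## 1. Introduction and overview

### 1.1. Arctic curves

A large random lozenge tiling has frozen and disordered regions, separated by an arctic curve. If the tiling is drawn as a family of non-intersecting paths of length $N$, this curve is the outermost path. It fluctuates by $N^{1/3}$ over times $N^{2/3}$, and on these scales the first few paths converge to the Airy line ensemble [6, 18]. For tilings of polygons this is a theorem of Aggarwal and Huang [2].

The same limit is expected for very general models. Paths near the arctic curve are far apart, so they should remember only their variance and the fact that they cannot meet.

### 1.2. Beyond determinants

Aggarwal and Huang [3] proved that a Brownian Gibbs line ensemble with an approximately parabolic top curve is the Airy line ensemble, up to an affine shift. The difficulty is then to show that macroscopic curvature survives down to times of order $N^{2/3}$. They ask whether this can be done for general random surfaces by applying a variational principle on smaller and smaller scales, as in [1].

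Airy limits have recently been obtained for alternating sign matrices [15] and the domain-wall six-vertex model [4], which are Yang–Baxter integrable, and for systems with dynamical loop equations [12]. Without such structure, Denisov, FitzGerald and Wachtel [7] treat ordered random walks, for instance with log-concave steps, when there are fewer than $N^{3/50}$ walks. At positive density, Giuliani, Mastropietro, Renzi and Toninelli [9] prove the Pokrovsky–Talapov law for the free energy of weakly interacting dimers.

### 1.3. The unweighted snake model

Johnston and Shiatis [13] consider bijections of $\mathbb Z^2$ that fix each point or move it right, up or down. These are the dimer covers of a non-planar graph, and those without two-cycles are called pure snake configurations. They show that pure snakes become exactly solvable after a Fibonacci reweighting. They remark that they would have preferred to study the unweighted model, which does not appear to be integrable.

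For general weights that model also lacks the log-concavity behind the monotone couplings commonly used for line ensembles. We know of no such coupling for non-planar dimers either. Our result, in words, is the following.

**Theorem 1.1.** *Unweighted pure snakes, and more generally non-colliding paths with bounded steps and short-range repulsion, are described by the Airy line ensemble near a typical curved point of their arctic boundary.*

The precise statement is Theorem 2.1. It answers the question of [3] for this class, with two limitations. The point on the curve is chosen at random, and the convergence holds after subtracting a random affine function. We do not prove that this function can be taken deterministic.

### 1.4. Overview of the article

- Section 2 states the main theorem and explains its proof.
- Section 3 gives applications.
- Section 4 proves estimates that are sharp up to constants.
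- Section 5 compares the paths with a classical chain.
- Section 6 proves the monotonicity formula.
- Section 7 identifies the local limit.

## 2. Statement of the main result

### 2.1. The model and the theorem

Fix integers $a<b$ and a probability law $p$ with support $\{a,\dots,b\}$. For $u\in(a,b)$ let $p_u$ be the exponential tilt of $p$ with mean $u$, and let $\sigma^2(u)$ be its variance. Let $L$ be the Cramér rate function of $p$, so that $L''=\sigma^{-2}$.

Fix an integer $R\ge b-a$ and a constant $\Gamma\ge1$. For integers $x_1>\dots>x_k$ define the **traffic** by
$$\mathrm{Tr}(x)=\#\{i:x_i-x_{i+1}\le R\}.$$
We consider one-step weights $T_k(x,y)$, $k\geq 1$, on such vectors with two properties.

**(W1)** $\displaystyle \Gamma^{-\mathrm{Tr}(x)}\prod_ip(y_i-x_i)\le T_k(x,y)\le\sum_{\pi\in\mathfrak S_k}\prod_ip(y_{\pi(i)}-x_i).$

**(W2)** For $j<k$, the weight $T_k(x,y)$ is within a factor $\Gamma$ of $T_j(x_{\le j},y_{\le j})\,T_{k-j}(x_{>j},y_{>j})$. The two are equal if $x_j-x_{j+1}>R$.

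For each $N$ take $n\ge\eta_0N$ paths $x_1(t)>\dots>x_n(t)$, $0\le t\le N$, where $\eta_0>0$ is fixed. Their endpoints are arbitrary, of size $O(N)$, and they may be required to stay above an arbitrary floor. Sample them with probability proportional to $\prod_tT_n(x(t),x(t+1))$. All steps of the sorted paths $x_i$ lie in $[a,b]$. We interpolate linearly in time.

For rational $\eta\in[0,\eta_0)$ the functions $N^{-1}x_{1+\lfloor\eta N\rfloor}(Nt)$ are uniformly Lipschitz. Passing to a subsequence and to a common probability space, we assume that they converge uniformly, almost surely, to limits $X^\eta$. These limits may be random. Put $\gamma=X^0$ and $q=-\gamma''$.

Call $t\in(0,1)$ **curved** if

- $\gamma$ has a second-order Taylor expansion at $t$, with $a<\gamma'(t)<b$ and $q(t)>0$, and
- $X^\eta\to\gamma$ uniformly near $t$ as $\eta\downarrow0$.

The second condition says that $\gamma$ is the boundary of the region filled by paths.

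Let $\mathbf t$ be uniform on $[0,1]$ and independent of the paths. When $\mathbf t$ is curved, write $\sigma=\sigma(\gamma'(\mathbf t))$ and set
$$\mathsf X=\Big(\frac{\sigma^4N}{2q(\mathbf t)}\Big)^{1/3},\qquad \mathsf T=\frac{2\mathsf X^2}{\sigma^2},\qquad \mathcal X^N_i(u)=\frac{x_i(N\mathbf t+\mathsf Tu)}{\mathsf X}.$$
For a line ensemble $\mathcal L$, let $[\mathcal L]$ be obtained by subtracting from every curve the affine function that agrees with $\mathcal L_1$ at $0$ and $1$. Let $\mathcal R_i(u)=\mathcal A_i(u)-u^2$ be the parabolic Airy line ensemble.

**Theorem 2.1.** *Assume (W1) and (W2), and that $\mathbf t$ is curved with positive probability. Conditionally on this event, $(\mathbf t,X,[\mathcal X^N])$ converges in law to $(\mathbf t,X,[\mathcal R])$, where $\mathcal R$ is independent of $(\mathbf t,X)$. The convergence is uniform on compact subsets of $\mathbb N\times\mathbb R$.*

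### 2.2. Proof ideas: large deviations, pressure and monotonicity

The top $k$ paths should have spacing $r=(N/k)^{1/3}$. Non-collision then costs about $kN/r^2$ in log-probability. We compute this cost with relative error $k^{-c}+r^{-c}$. To this accuracy the paths minimise
$$\int\Big(\sum_iL(\dot z_i)+\frac{\pi^2\sigma^2}{6}\sum_i(z_i-z_{i+1})^{-2}\Big)dt,$$
a discrete form of Matytsin's functional [11, 16]. The errors are summable over dyadic $k$ between a large constant and a small multiple of $N$.

For the minimiser, consider the pressure between paths $i$ and $i+1$, divided by $i$. This is proportional to the curvature of the centre of mass of the top $i$ paths. We show that the time average of a convex function of it decreases as $i$ decreases. So curvature cannot concentrate as we approach the edge, and it reaches the microscopic scale unchanged.

The limit is then identified by the following theorem.

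**Theorem A (Aggarwal–Huang [3]).** *Let $\mathcal L$ be a line ensemble indexed by $\mathbb N\times\mathbb R$ with the Brownian Gibbs property of variance one. Suppose that for each $\varepsilon>0$ there is $K$ such that, for all $u$,*
$$\mathbf P\big(|\mathcal L_1(u)+2^{-1/2}u^2|\le\varepsilon u^2+K\big)\ge1-\varepsilon.$$
*Then $\mathcal L$ has the law of $2^{-1/2}\mathcal R$ plus an independent affine function.*

## 3. Applications of the main result

### 3.1. Snakes and non-planar dimers

For $\chi\in[0,1]$ let
$$T_k(x,y)=\sum_\pi\chi^{\mathrm{inv}(\pi)}\prod_ip(y_{\pi(i)}-x_i),\tag{3.1}$$
where $\mathrm{inv}$ counts inversions. Property (W1) is clear.

For (W2), the permutations that preserve $\{1,\dots,j\}$ give exactly the product. Any other permutation of positive weight exchanges particles across the cut. The particles involved lie within $R$ of each other, so there are boundedly many, and $x_j-x_{j+1}\le R$. Swap their targets in pairs. This reduces $\mathrm{inv}$, keeps all steps in $[a,b]$, and is a bounded-to-one map. Hence (W2) holds.

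The case $\chi=0$ gives ordered random walks with step law $p$. The case $\chi=1$ gives walks that may jump over each other but never share a site. These are the dimer covers of the graph that joins a white vertex at $(t,x)$ to black vertices at $(t,x)$ and at $(t+1,x+s)$, $a\le s\le b$. The graph is non-planar when $b-a\ge2$.

Now take a generalised snake configuration as in [13], and record in each column the sites that do not move right. The inverse of the bijection matches these sites in consecutive columns by steps in $\{-1,0,1\}$. Its inversions are exactly the two-cycles. So (3.1) with three steps is the snake model with weight $\chi$ per two-cycle. The solvable model of [13] is $\chi=-1$, unweighted pure snakes are $\chi=0$, and the underlying non-planar dimer model is $\chi=1$.

We may also multiply (3.1) by $e^{-U}$, where $U$ is a sum of bounded non-negative terms, each depending on the steps of two particles that start within distance $R$. For $b-a=1$ this gives interacting lozenge tilings.

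**Corollary 3.1.** *Theorem 2.1 holds for all these models. In particular it holds for unweighted pure snakes with any positive weights, at the boundary of the frozen region of right moves.*

### 3.2. The Tracy–Widom law

Gaps are unaffected by an affine shift, and $\mathcal A_k(0)+(3\pi k/2)^{2/3}\to0$ in probability [21]. This gives a statement with no unspecified centring.

**Corollary 3.2.** *In the setting of Theorem 2.1,*
$$\mathsf X^{-1}\big(x_1(N\mathbf t)-x_k(N\mathbf t)\big)-(3\pi k/2)^{2/3}$$
*converges to the GUE Tracy–Widom law as $N\to\infty$ and then $k\to\infty$.*

### 3.3. Curved points exist

The limit shapes of these models are not explicit. The next result shows that Theorem 2.1 has content for every one of them.

**Theorem 3.3.** *Assume (W1) and (W2), and fix $u_0\in(a,b)$. Let $\phi$ be a strictly concave parabola on $[0,1]$ with $\phi'$ sufficiently close to $u_0$. Take $\lfloor\eta N\rfloor$ paths above the floor $\lfloor N\phi(t/N)\rfloor$, packed against it at times $0$ and $N$. If $\eta>0$ is small enough, then in every subsequential limit the set of curved points almost surely has positive measure.*

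## 4. Estimates up to constants

### 4.1. Windows

A **window** consists of:

- a slope $u_0\in(a,b)$ and a small $\varepsilon_0>0$, whose allowed size depends only on the weights and, locally uniformly, on $u_0$;
- an interval $J=[t_0-w_0,t_0+w_0]$, with middle half $J'$;
- a parabola $\phi$ with $\phi''=-q_0<0$ and $|\phi'-u_0|\le\varepsilon_0/4$ on $J$.

Put $\varepsilon_1=q_0w_0^2/1000$ and let $\eta$ be small, depending on the window. We work on the event
$$\Omega=\big\{|X^0-\phi|,\ |X^\eta-\phi|<\varepsilon_0\varepsilon_1/(100R)\text{ on }J\big\}.$$
Every curved point lies in the interior of $J'$ for some window with rational parameters and some such rational $\eta$ for which $\Omega$ holds. It therefore suffices to treat one window.

Constants $c,C$ depend on the weights and the window, but not on $\eta$, $k$ or $N$. "With high probability" means on $\Omega$, outside an event whose probability tends to zero. For $k\le\eta N$, let $r$ be an integer within a factor two of $(N/k)^{1/3}$, and put
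$$E=k^2r\asymp kN/r^2 .$$
Since $E\ge N^{1/3}/2$, the failure probabilities below allow union bounds over polynomially many choices.

Fix a smooth function $\mathsf L$ on $\mathbb R$ that equals $L$ within $20\varepsilon_0$ of $u_0$, with $0<\mathsf L''\le L''$ and with $\mathsf L''$ constant outside a compact subset of $(a,b)$.

### 4.2. Resampling

We resample the top $k$ paths on an interval $[s,s']$. The **data** are all remaining coordinates, including the floor $f=x_{k+1}$.

Let $S_i$ be the least concave function with the endpoint values of $x_i$ that lies above $f+k+1-i$. Call $(k,s,s')$ a **frame** if all slopes of these strings are within $\varepsilon_0$ of $u_0$. Define
$$\xi_i=x_i-S_i,\qquad \mathfrak m_i=-d\,L'(\dot S_i),\qquad \mathcal G=\sum_i\int\xi_i\,d\mathfrak m_i .$$
The measures $\mathfrak m_i$ are non-negative and have mass at most $C$. Also $\mathcal G\ge0$, because $S_i$ bends only where it touches its obstacle. Let $\mathcal T$ be the traffic of the top $k$ paths summed over $[s,s')$. Let $\#_k$ count the times in $[s,s')$ at which $x_k-x_{k+1}\le R$.

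Under a reference law $\hat{\mathbf P}$, the particle of rank $i$ takes an independent step with law $p_{\dot S_i(t)}$, after which the particles are sorted again. Let $\mathcal N$ be the event that no two particles ever share a site. Then for any event $A$,
$$\mathbf P(A,\ \#_k\le M\mid\text{data})\le\Gamma^M\mathcal Z^{-1}\,\hat{\mathbf E}\big[e^{-\mathcal G+C\varepsilon_0\mathcal T};A\cap\mathcal N\big].\tag{4.1}$$
Here $\mathcal Z$ is the expectation of $e^{-\mathcal G}\Gamma^{-\mathcal T-\#_k}$ for independent walks with step laws $p_{\dot S_i(t)}$, on the event that they stay ordered, stay above $f$ and reach the prescribed endpoints.

To prove (4.1), apply (W2) and (W1), tilt the steps, and sum by parts. This produces $e^{-\mathcal G}$ times a factor that depends only on the data. A permutation $\pi$ in (W1) produces the further factor
$$\exp\sum_i\big(L'(\dot S_i)-L'(u_0)\big)(y_i-y_{\pi(i)})\le e^{C\varepsilon_0\mathrm{Tr}(x)},$$
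because only particles with a close neighbour can change rank. This constant $C$ does not depend on $\varepsilon_0$.

The same inequality holds on any subinterval. If the strings have equal slopes there, the term $C\varepsilon_0\mathcal T$ is absent.

For a string $S$, write
$$\ell_t(u)=\mathsf L(\dot S(t)+u)-\mathsf L(\dot S(t))-\mathsf L'(\dot S(t))\,u\asymp u^2.$$

**Lemma 4.1 (Tubes).** *Let $|\dot y|\le15\varepsilon_0$, let $w\ge1$ with $w^2$ $C$-Lipschitz, and let $0<\delta\le1$. A walk with step laws $p_{\dot S(t)}$, started within $w/4$ of $S+y$, stays in $S+y+[-w/2,w/2)$ with probability at least*
$$\exp\Big(-(1+C\delta)\int\ell_t(\dot y)\,dt-C\delta^{-1}\Big(1+\sum_tw(t)^{-2}\Big)\Big).$$
*If $w$ is constant during the last $w^2$ steps and $\delta w\ge C$, we may require the walk to end within $\delta w$ of $S+y$, at the cost of a factor $(\delta/2)^{C/\delta}$.*

*Proof.* Let $Q$ tilt the steps to have the means of $S+y$. Cut time into stretches of length comparable to $w^2$. Where $w$ exceeds a large constant, Donsker's theorem gives probability $c$ per stretch of staying in the tube and returning to its middle half. Elsewhere, follow the nearest integer at cost $c$ per step. So the event $A$ in question has $Q(A)\ge c\exp(-C\sum w^{-2})$. The final requirement costs a factor $c\delta$, by the local limit theorem.

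Let $P$ be the original law. Hölder's inequality gives
$$P(A)\ge Q(A)^{1+1/\delta}\big(\mathbf E_Q(dQ/dP)^\delta\big)^{-1/\delta}.$$
By Taylor expansion, $\delta^{-1}\log\mathbf E_Q(dQ/dP)^\delta\le(1+C\delta)\int\ell_t(\dot y)$. ∎

To separate the paths near the ends of an interval we use
$$\omega(t)=\min\big(1,\ r^{-1}\sqrt{d/k},\ r^{-1}d/k\big),$$
where $d$ is the distance from $t$ to the nearer end. For $0<\delta\le1$,
$$\int\dot\omega^2\le\frac{C\log r}{kr^2},\qquad\int(1+\delta r\omega)^{-2}\le\frac N{\delta^2r^2}+\frac{Ck\log r}{\delta^2}.\tag{4.2}$$

**Lemma 4.2.** *Fix a frame. Let $F\ge0$ be a function of the paths with $\hat{\mathbf E}[e^{cF};\mathcal N]\le e^{CE}$. Then*
$$\mathbf P(\#_k\le E,\ F+\mathcal G>C'E\mid\mathrm{data})\le e^{-E},$$
*where $C'$ depends also on $c$ and $C$.*

*Proof.* A configuration $x$ contains at least $\mathrm{Tr}(x)/2$ disjoint close pairs. Every step in $[a,b]$ has probability bounded below, whatever the ranks. So the probability of no collision in the next $R$ steps is at most $e^{-c\mathrm{Tr}(x)}$. Hölder's inequality over the residues of time modulo $R$ gives
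$$\hat{\mathbf E}[e^{c_0\mathcal T};\mathcal N]\le e^{Ck},\tag{4.3}$$
with $c_0$ independent of $\varepsilon_0$. Take $\varepsilon_0$ so small that the coefficient of $\mathcal T$ in (4.1) is at most $c_0/2$.

Next apply Lemma 4.1 with $\delta=1$, $y_i=\varepsilon_0(k+1-i)r\omega$ and $w=1+\varepsilon_0r\omega/2$. These tubes are disjoint, lie above $f$, and force the correct endpoints. Inside them $\mathcal G\le CE$ and $\mathcal T+\#_k\le Ck^2$. By (4.2), $\mathcal Z\ge e^{-CE}$. Now use (4.1), Cauchy–Schwarz and Markov's inequality. ∎

Define the truncated variation
$$V_r(\xi)=\inf\{\mathrm{TV}(\xi'):\|\xi-\xi'\|_\infty\le r\}.$$
The oscillations of $\xi$ on $M$ non-overlapping intervals sum to at most $V_r(\xi)+2rM$.

Lemma 4.2 applies to
$$F=\mathcal T+r^{-1}\sum_iV_r(\xi_i)+\sum_i\sum_{B\in\Pi}\frac{(\Delta_B\xi_i)^2}{|B|}.\tag{4.4}$$
Here $\Pi$ is any family of at most $CN/r^2$ non-overlapping intervals determined by the data, and $\Delta_B$ is the increment over $B$.

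Indeed, under $\hat{\mathbf P}$ each $\xi_i$ is an independent centred walk plus a correction due to sorting. The corrections have total variation at most $C\mathcal T$ altogether, which (4.3) controls. For a centred walk, $V_r$ is at most $Cr$ times the number of successive moves of size $r$, and this number has exponential moment at most $e^{CN/r^2}$. The last term is handled by Hoeffding's inequality.

### 4.3. A sequence of frames

Let $k_*$ be a large constant.

**Proposition 4.3.** *With high probability there are frames $(k_l,s_l,s_l')$, with $k_0=\lfloor\eta N\rfloor$ and $k_l/4\le k_{l+1}\le k_l/2$, continuing until $k_l<4k_*$, with the following properties. Write $r_l=\lfloor(N/k_l)^{1/3}\rfloor$ and $f_l=x_{k_l+1}$, and let $S^{(l)}$ be the least concave majorant of $f_l$ on $[s_l,s_l']$.*

1. *There is an interval $I_l\supset NJ'$, determined by the data, at whose ends $S^{(l)}=f_l$ and on which $S_i=S^{(l)}+k_l+1-i$ for all $i$. On it, $x_1-S^{(l)}\le\varepsilon_0|I_l|$.*
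2. *For $l\ge1$, we have $\#_{k_l}\le CN/r_l^2$ and $V_{2r_l}(f_l-S^{(l)})\le CN/r_l$.*
3. *On $NJ'$, each of $\|S^{(l+1)}-S^{(l)}\|_\infty$, $\|f_{l+1}-S^{(l)}\|_\infty$ and $V_{r_l}(S^{(l+1)}-S^{(l)})$ is at most $CN/r_l$.*

*Moreover $\gamma$ is concave on $J'$, and for each fixed $l$,*
$$\frac1N\int_{NJ'}|\dot S^{(l)}(t)-\gamma'(t/N)|\,dt\le\frac C{r_l}+o(1).\tag{4.5}$$

*Proof.* Let $s_0$ and $s_0'$ maximise $f_0(t)-(u_0+\varepsilon_0/2)t$ and $f_0(t)-(u_0-\varepsilon_0/2)t$ on $NJ$. They lie within $\varepsilon_1N/(10R)$ of its ends. All strings then have slopes within $\varepsilon_0/2$ of $u_0$. Also $\#_{k_0}\le N\le E$.

Suppose that frame $l$ has slopes within $e_l$ of $u_0$ and satisfies $\#_{k_l}\le E$. Apply Lemma 4.2 to (4.4), with a union bound over frames. By averaging over the index, there is $k_{l+1}\in[k_l/4,k_l/2]$ with
$$\#_{k_{l+1}}\le CN/r_l^2,\qquad V_{r_l}(\xi_{k_{l+1}+1})\le CN/r_l.$$
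For $k_l\geq 4k_*$, the first bound is at most the next value of $E$. By the second, $f_{l+1}$ is within $CN/r_l$ of its string.

Let $s_{l+1}$ and $s_{l+1}'$ maximise $f_{l+1}(t)-(u_0\pm(e_l+r_l^{-1/2}))t$ on $[s_l,s_l']$. The ends move by at most $CNr_l^{-1/2}$. Since steps are bounded, so do the endpoints of all paths. Thus we may take $e_{l+1}=e_l+Cr_l^{-1/2}$.

We have $\sum_lr_l^{-1/2}\le C\eta^{1/6}$. For small $\eta$ the induction therefore continues, and all floors and endpoints stay within $\varepsilon_1N$ of $N\phi(\cdot/N)$. All strings stay within $2\varepsilon_1N$ of it. In the last frame, (4.4) shows that $x_1$ is within $o(N)$ of its string.

By the choice of $\varepsilon_1$, the string $S_1$ cannot be affine on an interval of length $w_0N/4$. So it touches its obstacle on both sides of $NJ'$. Each $S_i-(k_l+1-i)$ lies between $S^{(l)}$ and $S_1-k_l$, and these two agree between such contact times. This proves (1).

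For (2) and (3) we use a contraction property. If $S$ is concave and $S'$ is the least concave majorant of $S+\xi$, then $\mathrm{TV}(S'-S)\le\mathrm{TV}(\xi)$. Indeed, on each interval without contact, $S'-S$ is convex, lies above $\xi$, and agrees with $\xi$ at the ends. Taking majorants also contracts the uniform norm, so $V_r(S'-S)\le V_r(\xi)$. Apply this to $\xi_{k_{l+1}+1}$.

The last majorant, rescaled, converges to $\gamma$ on $J'$, so $\gamma$ is concave there. Sum (3) over the later frames. On any fixed partition of $J'$, the absolute increments of $N^{-1}S^{(l)}(N\cdot)-\gamma$ then sum to at most $C/r_l+o(1)$. Both functions are concave with bounded slopes, so refining the partition gives (4.5). ∎

## 5. Comparison with a classical chain

### 5.1. The chain

Fix a frame with $l\ge1$ and drop the index $l$. We work on $I$, with the common string $S$. Put
$$\mathfrak m=-d\,L'(\dot S),\qquad\sigma_t=\sigma(\dot S(t)),\qquad\kappa_t=\pi^2\sigma_t^2/6.$$
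Call $y\in H^1(I)^k$ **admissible** if $y_1>\dots>y_k\ge f-S$ and $y_i=x_i-S$ at the ends of $I$. Define
$$\mathcal K(y)=\sum_i\int\ell_t(\dot y_i)\,dt,\qquad\mathcal G(y)=\sum_i\int y_i\,d\mathfrak m,$$
$$\mathcal E(y)=\mathcal K(y)+\mathcal G(y)+\sum_{i<k}\int\frac{\kappa_t\,dt}{(y_i-y_{i+1})^2}.$$
All three terms are non-negative, and $\mathcal K+\mathcal G$ equals $\sum_i\int\mathsf L(\dot S+\dot y_i)$ up to a constant.

By convexity, $\mathcal E$ has a unique admissible minimiser $z$, which we call the **chain**. Its gaps $g_i=z_i-z_{i+1}$ never vanish, since $2|\dot g/g|\le\dot g^2+g^{-2}$.

Let $\delta_l=\lfloor\min(k_{l+1},r_l)^{1/100}\rfloor^{-1}$.

**Proposition 5.1.** *With high probability, for all $l\ge1$ the chain satisfies $\mathcal E(z)\le CE$, and consecutive chains satisfy*
$$\frac1{k_lN}\sum_{i\le k_{l+1}/2}\int_{NJ'}\min\Big(1,\Big|\frac{r_l}{g_i^{(l)}}-\frac{r_l}{g_i^{(l+1)}}\Big|\Big)dt\le C\sqrt{\delta_l}.$$

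We show that both chains are close to the actual paths. In both frames we use $r=r_l$, $\delta=\delta_l$ and
$$m=\delta^{-10},\qquad h=\delta^{-2}r^2,\qquad H=\delta^{-12}r^2.$$
Note that $\delta$ is small and that $k,r\ge\delta^{-100}$.

Divide the paths, from the top, into **groups** of $m$. Fewer than $m$ paths are left over. If group $j$ has mean gap $\bar g_j$, put $\varrho_j=(\bar g_j+\delta r)^{-1}$.

By Proposition 4.3(2), we can **mark** at most $Cr\delta^{-2}$ integer times, depending only on the data, with the following property. Between consecutive marks, $\mathfrak m$ has mass at most $\delta/r$, and $f-S$ oscillates by at most $\delta^2kr$. In particular $\ell_t$ and $\kappa_t$ vary there by a factor $1+O(\delta/r)$.

### 5.2. The cost of not colliding

**Lemma 5.2.** *Let $M\ge\delta mr/2$, $|u-u_0|\le\varepsilon_0$ and $|u_i-u|\le\delta$. If a real function $F$ on $(\mathbb Z/M)^m$ vanishes whenever two coordinates agree, then*
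$$\Big\|F*\bigotimes_ip_{u_i}\Big\|_2\le\exp\Big(-(1-C\delta)\frac{\pi^2\sigma^2(u)m^3}{6M^2}\Big)\|F\|_2.$$

*Proof.* Let $\|F\|_2=1$, and write the square of the left side as $1-\Delta$. We may assume $\Delta\le Cm^3/M^2$. Split $F=F_0+F_1$, where $F_0$ contains the frequencies of Euclidean norm at most $\delta$. Regard $F_0$ as a trigonometric polynomial on $(\mathbb R/M)^m$. Plancherel's identity and aperiodicity give
$$\sigma^2(u)\|\nabla F_0\|_2^2\le(1+C\delta)\Delta,\qquad\|F_1\|_2^2\le C\Delta/\delta^2.$$
On each diagonal $x_i=x_j$, the integral of $F_0^2$ equals its lattice sum, which is at most $\|F_1\|_2^2$.

Consider one component of the complement of the diagonals. Lengthen every cyclic gap by $d=\delta M/m$, obtaining points $\tilde x$ on a circle of length $M'=(1+\delta)M$. Let
$$\Psi=\prod_{i<j}|\sin(\pi(\tilde x_i-\tilde x_j)/M')|,$$
the free-fermion ground state [8]. It satisfies $-\nabla^2\Psi=\lambda\Psi$ with $\lambda=\pi^2m(m^2-1)/(3M'^2)$. The normal derivative of $\log\Psi$ on the boundary is at most $Cm/d$ in absolute value.

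Expand $\int|\nabla F_0-F_0\nabla\log\Psi|^2\ge0$, integrate by parts, and sum over components. This gives
$$\|\nabla F_0\|_2^2\ge\lambda\|F_0\|_2^2-Cm^3d^{-1}\|F_1\|_2^2\ge(1-\delta)\lambda-\delta\Delta .$$
The lemma follows. ∎

Let $\Pi$ be the partition of $I$ by the marks and by $h\mathbb Z$. Let $\bar y$ be the linear interpolation of the actual paths $x_i-S$ along $\Pi$. Put
$$\mathcal I=\sum_t\sum_jh\kappa_tm\varrho_j(t)^2,$$
where $t$ ranges over the points of $h\mathbb Z$ for which $[t,t+h]\subset I$ contains no mark.

**Lemma 5.3.** $\hat{\mathbf E}\big[e^{(1-C\delta)(\mathcal K(\bar y)+\mathcal I)};\mathcal N\big]\le e^{\delta E}.$

*Proof.* The partition has at most $C\delta^2N/r^2$ intervals. It suffices to bound the conditional expectation on each of them by $\delta^{-Ck}$.

Label the particles at the start of the interval. They then move independently. Sorting decreases $\mathcal K$, by convexity, so we may use the labelled displacements $\Delta_i$. By Chernoff's bound, each particle contributes at most $C/\delta$ to $\hat{\mathbf E}e^{(1-C\delta)\mathcal K}$. This deals with the intervals that do not contribute to $\mathcal I$, with the leftover paths, and with groups having $\bar g_j>r/\delta$.

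For any other group, keep only the requirement that its own members do not collide. Its term in $\mathcal I$ is at most $C\delta^{-14}$. The probability that a member moves by more than $\delta mr/4$ relative to $S$ is at most $e^{-c\delta^{-16}}$. By Hölder's inequality, this event contributes at most $\delta^{-Cm}e^{C\delta^{-14}-c\delta^{-15}}$.

Otherwise each kinetic term is at most $\Delta_i^2/(2\Sigma)+1$, where $\Sigma=\sum_t\sigma_t^2$. Use
$$e^{\Delta^2/2\Sigma}\le2\sum_\theta e^{\theta\Delta-\theta^2\Sigma/2},$$
summed over $\theta\in\Sigma^{-1/2}\mathbb Z$ with $|\theta|\le C\delta^{-7}/r$. Since $|\theta|^3h\le1$, each term is a change of measure up to a bounded factor. At total cost $\delta^{-Cm}$, it remains to bound the probability that slightly tilted walks do not collide and move by at most $\delta mr/4$.

Such walks also do not collide modulo $M=\lfloor m/\varrho_j\rfloor$. After $r^2$ steps, their mass function has $\ell^2$ norm at most $(C/r)^{m/2}$. Apply Lemma 5.2 to each remaining step, and then Cauchy–Schwarz. The probability is at most
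$$(CM/r)^{m/2}\exp\big(-(1-C\delta)h\kappa_tm\varrho_j^2\big).$$
Since $M/r\le\delta^{-C}$, this suffices. ∎

### 5.3. Smoothing

Choose a grid of mesh $H$, and call its intervals **cells**. A cell is **regular** if it contains no mark and is at distance at least $kr^2$ from the ends of $I$. It is **good** if it and both its neighbours are regular. The remaining time, outside good cells, is at most $C\delta^4N$.

Let $y$ be admissible, with gaps at least $1$ and $\mathcal K(y)\le CE$. Define $y^\flat$ in three steps.

1. Replace $y$ by its linear interpolation on each regular cell.
2. At each end of a good cell, move each group towards the equally spaced configuration with the same extreme points, by the fraction $\min(1,r/(\delta\bar g_j))$. Interpolate again on regular cells.
3. Add $\lambda_i\omega(t)$. Here $\lambda_k=\delta kr$, and $\lambda_i-\lambda_{i+1}$ equals $\delta mr$ if $i$ is the last member of a group, and $\delta r$ otherwise.

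The result is admissible, since step 1 violates the floor by at most $\delta^2kr$. Moreover
$$\mathcal K(y^\flat)+\mathcal G(y^\flat)\le\mathcal K(y)+\mathcal G(y)+C\delta E.\tag{5.1}$$
For step 1, use Jensen's inequality for $\mathcal K$, and note that $\mathcal G$ changes by at most $(\delta/r)\sum_i\int|\dot y_i|\le C\delta E$. Step 2 moves points by at most $mr/\delta$, so it changes velocities by at most $C\delta/r$. For step 3, use $\lambda_1\le C\delta kr$ and (4.2).

Put $\hat g=\min(\bar g_j,r/\delta)+\delta r$ at the left end of a good cell, and define $\hat g'$ likewise at the right end. On this cell, each gap of $y^\flat$ within group $j$ is at least the linear interpolation of $\hat g$ and $\hat g'$. The inverse square of that interpolation has integral
$$\frac H{\hat g\hat g'}=\frac H2\Big(\frac1{\hat g^2}+\frac1{\hat g'^2}\Big)-\frac H2\Big(\frac1{\hat g}-\frac1{\hat g'}\Big)^2.\tag{5.2}$$
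Also $\hat g^{-2}\le\varrho_j^2+\delta^2/r^2$. By (4.2), all other gaps and times contribute at most $C\delta E$ to $\mathcal E(y^\flat)$.

### 5.4. The partition function

Let $\mathcal Z$ now refer to the interval $I$, with $\mathcal G$ as defined in Section 5.1.

**Lemma 5.4.** *If $\mathcal E(z)\le CE$, and $x_1-S\le\varepsilon_0|I|$ at both ends of $I$, then $\mathcal Z\ge\exp(-\mathcal E(z)-C'\delta E)$.*

*Proof.* **Bounding the velocities.** Consider functions with slopes in $[u_0-3\varepsilon_0,u_0+3\varepsilon_0]$. Let $F_i$ be the least such function above $f$ and above the endpoints of $x_i$. By the hypothesis, it passes through these endpoints. Replace $S+z_i$ by its maximum with $F_i$, and then by the largest such function below that maximum.

Both operations preserve the weak order, the floor and the endpoints. The first replaces pieces of the path by V-shapes lying above them. The second replaces pieces by tents lying below them. By convexity of $\mathsf L$, neither increases $\mathcal K+\mathcal G$.

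Wherever a path has changed, its slope is $u_0\pm3\varepsilon_0$. So the changed times have total measure at most $CE$, summed over paths.

Now subtract $S$, add $5k+1-i$, and join linearly to the true endpoints during the first and last $k/\varepsilon_0$ steps. We obtain an admissible $y$ with $|\dot y_i|\le10\varepsilon_0$, whose gaps and distance to the floor are at least $1$. It satisfies
$$\mathcal K(y)+\mathcal G(y)+\sum_i\int\frac{\kappa_t\,dt}{(y_i-y_{i+1}+\delta r)^2}\le\mathcal E(z)+C\delta E.\tag{5.3}$$

We make the walks follow $S+y^\flat$. Their deviations $\zeta_i$ will be at most $\delta mr/3$ always, and at most $\delta^2r$ at the ends of good cells. Different groups then stay apart, and $\mathcal G\le\mathcal G(y^\flat)+\delta E$.

**Tubes.** Apply Lemma 4.1 with $w=1+\delta r\omega/2$ in three cases: outside good cells, for leftover paths, and for a group in a good cell where some member has $|\dot y_i^\flat|>r^{-1/2}$. The last case concerns a fraction at most $Cm/r$ of all groups and cells. Beyond the kinetic term, the total cost in log-probability is at most $C\delta E$. Close encounters occur only within time $Ck\delta^{-2}$ of the ends, so their cost is also at most $C\delta E$.

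**The remaining groups.** Tilt the walks to have the means of $S+y^\flat$. Summation by parts shows that, on our event, the log-density of the tilt for one path in one cell differs from its kinetic energy by at most $C\delta^2r|\dot y_i^\flat|+C\delta mr\,\mathfrak m(\text{cell})$. These errors sum to at most $C\delta E$.

Split the cell into intervals of length $h$. On one of them, let $g\ge\delta r$ be the minimum of the interpolation used in (5.2).

Sakhanenko's theorem [19] couples $h$ independent, centred, uniformly bounded variables with Gaussians of the same variances, so that the maximal discrepancy $D$ of their partial sums has $\mathbf Ee^{cD}\le Ch$. Our variances are within $Cr^{-1/2}$ of a constant $\sigma^2$. So the increments of the $\zeta_i$ can be coupled within $\delta^2r/2$ of independent Brownian motions of variance $\sigma^2$, except with probability $e^{-r^{1/3}}$.

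Require the Brownian endpoints to return each $\zeta_i$ to within $\delta^2r$ of zero. This has probability at least $\delta^{Cm}$. Require also that the Brownian bridges, when placed at equal spacing $g_0=g-5\delta^2r$, do not meet. By the Karlin–McGregor formula [14] and a Vandermonde determinant, this has probability
$$\prod_{i<j}\big(1-e^{-(j-i)g_0^2/\sigma^2h}\big)\ge\exp\Big(-\frac{\pi^2\sigma^2mh}{6g_0^2}\Big)\ge e^{-C\delta^{-14}}.$$
On this event the walks stay more than $R$ apart. The coupling error is negligible in comparison. So is the probability $e^{-c\delta^{-16}}$ that a bridge exceeds $\delta mr/4$.

Multiply these bounds. Beyond $\mathcal K(y^\flat)+\mathcal G(y^\flat)+C\delta E$, the cost is at most $1+C\delta$ times the sum of $\kappa m$ times (5.2), over groups and good cells. Average over the position of the grid, and apply Jensen's inequality within each group. For some position, this cost is at most the third term of (5.3) plus $C\delta E$. Conclude by (5.1) and (5.3). ∎

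### 5.5. Proof of Proposition 5.1

Lemma 4.2 and (4.4) show that, with high probability, $\mathcal K(\bar y)+\mathcal G(x-S)\le CE$ and
$$\mathcal G(\bar y)\le\mathcal G(x-S)+\frac\delta r\sum_i\big(V_r(\xi_i)+2r|\Pi|\big)\le\mathcal G(x-S)+C\delta E.$$
Lift $\bar y$ by $\min(\delta^2kr,2Rd)$, where $d$ is the distance to the ends. The result $y$ is admissible, and $\mathcal K+\mathcal G$ has increased by at most $C\delta E$. Adding $(k+1-i)r\omega$ to $y_i$ gives a competitor of energy at most $CE$. Hence $\mathcal E(z)\le CE$.

Now apply (4.1) on $I$, using $\#_k\le CE/k\le\delta E$ and Lemmas 5.3 and 5.4. With high probability,
$$\mathcal K(\bar y)+\mathcal G(x-S)+\mathcal I\le\mathcal E(z)+C\delta E.$$
Average over the $H/h$ grids contained in $h\mathbb Z$. By (5.1) and (5.2), the average of
$$\mathcal E(y^\flat)-\mathcal E(z)+c\sum_{\text{good cells}}\sum_jmH\Big(\frac1{\hat g}-\frac1{\hat g'}\Big)^2$$
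is at most $C\delta E$.

For $g,g'>0$ we have $g'^{-2}-g^{-2}+2g^{-3}(g'-g)\ge(1/g'-1/g)^2$. Since $z$ is the minimiser, it follows that
$$\mathcal E(y^\flat)-\mathcal E(z)\ge c\sum_i\int(1/g_i^\flat-1/g_i)^2\,dt,$$
where $g_i^\flat$ are the gaps of $y^\flat$.

Take a gap $i$ within group $j$, and a good cell with left end $t$. On this cell, $1/g_i^\flat$ is within $|1/\hat g-1/\hat g'|+C\delta/r$ of $\varrho_j(t)$. So, on average over grids,
$$\sum_{\text{good cells}}\sum_j\sum_{i\text{ within }j}\int_{\text{cell}}\big(1/g_i-\varrho_j(t)\big)^2\le C\delta E.$$
The numbers $\varrho_j(t)$ belong to the actual paths, and are the same in both frames. The omitted gaps and times form a fraction at most $C\delta^4$. The triangle inequality and Cauchy–Schwarz finish the proof. ∎

## 6. The monotonicity formula

### 6.1. Pressure per path

For the chain in frame $l$, define
$$P_i=\frac{\pi^2}{3g_i^3},\qquad P_0=0,\qquad v_i=\frac{NP_i}i,\qquad\mu_i=\ell_t'(\dot z_i).$$
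Only the lowest path meets the floor. For $i<k$ the Euler–Lagrange equation is
$$\dot\mu_i=\mathfrak m-\sigma_t^2(P_i-P_{i-1}).\tag{6.1}$$
Proposition 5.1 gives $\sum_i\int\mu_i^2\le CE$.

Fix a smooth function $\vartheta\ge0$ that is positive exactly on the interior of $J'$. Let $\Phi(v)=e^{-v}$. Write $\langle\cdot\rangle_l$ for the average over $i\in\Lambda_l=(k_{l+1}/2,k_{l+1}]$. Using the chain in frame $l$, set
$$A_l=\frac1N\int\vartheta(t/N)^2\sigma_t^2\,\langle\Phi(v_i)\rangle_l\,dt,\qquad D_l=\frac1N\int\vartheta(t/N)^2\Big\langle\Big(\tau\frac d{dt}\Theta(v_i)\Big)^2\Big\rangle_{l+1}dt.$$
Here $\tau=N/r_l$ and $\Theta(v)=\int_0^ve^{-s/2}s^{-2/3}ds$. The map $\Theta$ is a homeomorphism from $[0,\infty]$ onto a compact interval.

**Proposition 6.1.** *With high probability, $A_{l+1}+cD_l\le A_l+C\sqrt{\delta_l}$ for all $l\ge1$ for which these terms are defined.*

*Proof.* Subtracting consecutive equations (6.1) removes $\mathfrak m$ and gives
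$$i(\dot\mu_i-\dot\mu_{i+1})=\frac{\sigma_t^2}N\Big(i(i+1)(v_{i+1}-v_i)+i(i-1)(v_{i-1}-v_i)\Big).\tag{6.2}$$
Define
$$W_j=\langle1_{i\le j}\rangle_{l+1}-\langle1_{i\le j}\rangle_l\in[0,1],\qquad G_i=\sum_{j\ge i}\frac{W_j}{j(j+1)}.$$
Then $0\le G_i\le C/k$, with $G_i\ge c/k$ on $\Lambda_{l+1}$ and $G_i=0$ for $i\ge k_{l+1}$. The increments of $iG_i$ are $O(1/k)$.

Multiply (6.2) by $\vartheta^2G_i\Phi'(v_i)$, sum over $i$, and integrate in time. Since $0<\Phi''\le1$,
$$\Phi'(v)(v'-v)\le\Phi(v')-\Phi(v)-\tfrac12\big(\Phi'(v')-\Phi'(v)\big)^2.$$
After two summations by parts, the right side is therefore at most
$$\frac1N\int\vartheta^2\sigma_t^2\big(\langle\Phi(v_i)\rangle_l-\langle\Phi(v_i)\rangle_{l+1}-B\big)dt,$$
where
$$B=\frac12\sum_{i\geq 2}G_i\,i(i-1)\big(\Phi'(v_i)-\Phi'(v_{i-1})\big)^2.$$

On the left side, integrate by parts in time. One resulting term is
$$-\int\vartheta^2\sum_iiG_i\Phi''(v_i)\,\dot v_i\,(\mu_i-\mu_{i+1})\,dt.$$
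Now $\mu_i-\mu_{i+1}$ has the sign of $\dot g_i$ and is comparable to it, while $\dot v_i$ has the opposite sign. So every summand contributes non-negatively. On $\Lambda_{l+1}$ we have $|\dot g_i|\asymp rv_i^{-4/3}|\dot v_i|$, so this term is at least $cD_l$.

In the other term the derivative falls on $\vartheta^2$. Summing by parts in $i$ bounds its absolute value by
$$\frac CN\int\vartheta\Big(\frac1k\sum_i|\mu_i|+\sum_{i\ge2}iG_i|\mu_i|\,|\Phi'(v_i)-\Phi'(v_{i-1})|\Big)dt\le\frac Cr+\frac1N\int\vartheta^2\sigma_t^2B\,dt.$$
Here we used Cauchy–Schwarz and $\sum_i\int\mu_i^2\le CE$. The terms involving $B$ cancel, and we obtain
$$\frac1N\int\vartheta^2\sigma_t^2\langle\Phi(v_i)\rangle_{l+1}\,dt+cD_l\le A_l+C/r.$$

It remains to replace the chain of frame $l$ by that of frame $l+1$ in the integral. On $\Lambda_{l+1}$, $\Phi(v_i)$ is a bounded Lipschitz function of $r/g_i$, so Proposition 5.1 applies. Also, concave functions with bounded slopes at uniform distance $CN/r$ have slopes at mean distance at most $Cr^{-1/2}$. This controls the change in $\sigma_t^2$. The total change is at most $C\sqrt{\delta_l}$. ∎

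The errors satisfy
$$\sum_{l_1\le l\le l_2}\sqrt{\delta_l}\le C\big(r_{l_1}^{-1/200}+k_{l_2}^{-1/200}\big).\tag{6.3}$$

We also need to relate $v_i$ to curvature. Averaging (6.1) over the top $i$ paths gives
$$\frac1i\sum_{j\le i}\dot\mu_j=\mathfrak m-\sigma_t^2v_i/N.$$
Let $\varphi$ be a fixed smooth probability density, rescaled to have support $[-K\tau,K\tau]$. For $i\in\Lambda_l\cup\Lambda_{l+1}$, convolution gives
$$\frac1N\int\big|\varphi*(\sigma^2v_i)-N\varphi*\mathfrak m\big|\,dt\le\frac C{K\tau}\cdot\frac Nr=\frac CK.\tag{6.4}$$
The integral is over times at distance at least $K\tau$ from the ends of $I$.

### 6.2. Macroscopic scales

Since $\gamma$ is concave on $J'$, the function $q\ge0$ is defined almost everywhere there. With $\sigma=\sigma(\gamma'(t))$, put
$$A_*=\int\vartheta^2\sigma^2\,\Phi(q/\sigma^4)\,dt.$$

**Lemma 6.2.** *Let $\varepsilon>0$ and let $l_0$ be large. For large $N$, outside a subset of $\Omega$ of probability $\varepsilon$, there is $l\in[l_0,2l_0]$ with $|A_{l+1}-A_*|\le\varepsilon$.*

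*Proof.* The numbers $A_l$ are bounded. By Proposition 6.1 and (6.3), some $l\in[l_0,2l_0]$ has $D_l\le C/l_0$. We let $N\to\infty$, then $l_0\to\infty$, then $K\to\infty$.

By (4.5), replacing $\mathfrak m$ in (6.4) by $-d\,L'(\gamma'(t/N))$ costs at most $C/K+o(1)$. Since $K\tau/N\to0$, Lebesgue's differentiation theorem shows that $\varphi*(\sigma^2v_i)$ tends in measure to $q/\sigma^2$.

The oscillation of $\Theta(v_i)$ on $[t-K\tau,t+K\tau]$ has weighted mean at most $CK\sqrt{D_l}+o(1)$, over $t$ and $i\in\Lambda_{l+1}$. So on most of these intervals, $v_i$ is uniformly close to a constant in $[0,\infty]$. Its weighted average identifies this constant as $q/\sigma^4$. Thus $\Phi(v_i)\to\Phi(q/\sigma^4)$ in measure. Passing to the next chain costs at most $C\sqrt{\delta_l}$. ∎

Let $l(k)$ be the last index with $k_l\ge k$. Lemma 6.2, Proposition 6.1 and (6.3) give the estimate that we carry to the microscopic scale:
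$$\limsup_{k\to\infty}\limsup_{N\to\infty}\mathbf E[A_{l(k)};\Omega]\le\mathbf E[A_*;\Omega].\tag{6.5}$$

### 6.3. Proof of Theorem 3.3

Take $J=[0,1]$ and $k_0=n$, and use the given floor in place of $x_{k_0+1}$. The event $\Omega$ was used only to start Proposition 4.3, and here the boundary conditions do that directly. No cut is needed at $l=0$, and $|f_0-S^{(0)}|\le1$. So Sections 5 and 6 apply from $l=0$.

The first chain has $\mathcal K(z)+\mathcal G(z)\le CE$ and $z_i\ge-1$. The rescaled measure $\mathfrak m$ converges to one with density bounded below. The rescaled centre of mass of $z$ is equicontinuous in $N$, by the bound on $\mathcal K$. Hence, for large $N$,
$$\frac1N\int_{NJ'}\sum_iz_i\,dt\le CE.$$
Since $\sum_iz_i\ge\sum_iig_i-k$, the mean gap in $\Lambda_0$ is at most $Cr$. It follows that
$$A_0\le\frac1N\int\vartheta^2\sigma_t^2\,dt-c,$$
with $c$ independent of $\eta$.

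Proposition 6.1, Lemma 6.2 and (4.5) now give $A_*\le\int\vartheta^2\sigma^2-c+C\eta^{1/600}$ almost surely. For small $\eta$, this forces $q>0$ on a subset of $J'$ of positive measure. Proposition 4.3(3) gives the second condition in the definition of a curved point. ∎

## 7. The local limit

We work on $\Omega\cap\{\mathbf t\in J'\}$. Consider the curves
$$\mathcal L_i^N(u)=N^{-1/3}x_i(N\mathbf t+N^{2/3}u)$$
modulo a common affine function. For now we allow their gaps to converge to $+\infty$.

### 7.1. Tightness and the Gibbs property

Fix a large $k$, and use frame $l(k)$. Here $r$ and $E$ are of order $N^{1/3}$. Under $\hat{\mathbf P}$, the paths $x_i-S$ on $I$ are the order statistics of at most $4k$ independent centred walks.

Divide time into intervals of length $N^{2/3}$. Suppose that an event on such an interval occurs, together with no collision there or in the next interval, with conditional $\hat{\mathbf P}$-probability at most $\varepsilon$. Apply Lemma 4.2 to $\log(1/\varepsilon)$ times the number of its occurrences, treating even and odd intervals separately. With high probability it occurs on a fraction at most $C_k/\log(1/\varepsilon)$ of the intervals.

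This applies to a large modulus of continuity. It also applies to two paths coming within $\varepsilon'N^{1/3}$ of each other, with $\varepsilon\to0$ as $\varepsilon'\to0$. Indeed, their difference is then likely to return many times to within $R$ of zero, and each return has probability bounded below of producing a collision.

The string $S$ is concave with bounded slopes. So its rescaling near $N\mathbf t$ is tight modulo affine functions. Along a subsequence, jointly with $(\mathbf t,X)$ and for all $k$, we obtain limits $\mathcal L_i$ and $\mathcal S$. The increments are continuous, and the gaps lie in $(0,\infty]$.

We now condition on $(\mathbf t,X)$ and write $\sigma=\sigma(\gamma'(\mathbf t))$. The limit is stationary modulo affine functions, since $\mathbf t$ is uniform.

It also has the Brownian Gibbs property with variance $\sigma^2$, modulo affine functions. The argument is the usual one [6, 20]. On a bounded rescaled interval, the first $j$ gaps exceed $R$ with probability tending to one. Given this event and the exterior, (W1) and (W2) say that the top $j$ paths are independent $p$-bridges conditioned on it. These bridges converge to Brownian bridges, for which the conditioning has positive probability. Conditioning on $X$ has no effect, since $X$ is a limit of functions of the exterior.

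### 7.2. The curvature

The measure $-\mathcal S''$ is stationary with finite intensity. By the ergodic theorem,
$$\mathcal S(u)=-\tfrac12q'u^2+o(u^2)\qquad\text{as }|u|\to\infty,$$
for some random $q'\ge0$. By (4.4), $\mathcal L_i-\mathcal S$ has stationary increments with integrable local oscillation, so it grows at most linearly. Hence every $\mathcal L_i$ has the same asymptotics, and $q'$ does not depend on $k$.

Over each subinterval of $J'$, Fatou's lemma bounds the integral of $\mathbf E[q'\mid\mathbf t,X]$ by the decrease of $\gamma'$. Lebesgue differentiation then gives
$$\mathbf E[q'\mid\mathbf t,X]\le q(\mathbf t).\tag{7.1}$$

On the other hand, $\sigma_t$ is nearly constant on most intervals of length $2K\tau$. Jensen's inequality and (6.4) therefore give
$$A_{l(k)}\ge\frac1N\int\vartheta^2\sigma_t^2\,\Phi\big(N\varphi*\mathfrak m/\sigma_t^2\big)\,dt-\frac CK-o(1).$$
As $N\to\infty$ and then $K\to\infty$, the argument of $\Phi$ at time $N\mathbf t$ converges to $q'/\sigma^4$. By (6.5),
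$$\mathbf E\big[\vartheta(\mathbf t)^2\sigma^2\Phi(q'/\sigma^4);\Omega\big]\le\mathbf E\big[\vartheta(\mathbf t)^2\sigma^2\Phi(q/\sigma^4);\Omega\big].$$
Since $\Phi$ is decreasing and strictly convex, this and (7.1) imply that
$$q'=q(\mathbf t)\quad\text{almost surely}.$$

Suppose from now on that $q(\mathbf t)>0$. Then all gaps are finite. For if gap $j$ were infinite, the Gibbs property would make $\mathcal L_1+\dots+\mathcal L_j$ a free Brownian bridge on every interval. This is incompatible with quadratic decay.

### 7.3. Choosing the affine function

Theorem A concerns an actual line ensemble, so one more step is needed.

**Lemma 7.1.** *An ensemble with finite gaps that has the Brownian Gibbs property modulo affine functions has the same law, modulo affine functions, as a Brownian Gibbs line ensemble.*

*Proof.* Take finitely many non-intersecting Brownian bridges above a floor. Let $\nu$ be the number of them above a given level at a given time. We claim that $\operatorname{Var}\nu\le\mathbf E\nu$.

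By approximation, it suffices to prove this for Bernoulli bridges, that is, for lozenge tilings. Superpose two independent tilings. Given the resulting double-dimer loops, their orientations are independent and fair (see, for example, [10, 17]). The difference $\nu-\nu'$ is a sum of one sign for each loop surrounding the given point. Each such loop crosses the half-line above that point at a particle of one of the two tilings. So $2\operatorname{Var}\nu\le\mathbf E(\nu+\nu')$, as claimed.

Chebyshev's inequality now gives $\mathbf P(\nu=0)\le1/\mathbf E\nu$. So the $j$th bridge exceeds the $\varepsilon$-quantile of the top bridge with probability at most $1/(j\varepsilon)$.

Condition the ensemble on everything outside its top $n$ curves on $[-n,n]$, using a representative determined by these data. Let $\mathcal L'$ be a conditionally independent copy. For $u\in\{0,1\}$ and $j\le n$,
$$\mathbf P\big(\mathcal L_1(u)-\mathcal L_1'(u)>M\big)\le\varepsilon+\frac1{j\varepsilon}+\mathbf P\big(\mathcal L_1(u)-\mathcal L_j(u)>M\big).$$
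Thus $\mathcal L_1(u)$ is tight about its conditional median, uniformly in $n$.

Subtract the affine function through the two conditional medians. The resulting ensembles are tight, and the $n$th has the Gibbs property for its top $n$ curves on $[-n,n]$. Any subsequential limit is as required. ∎

*Proof of Theorem 2.1.* Condition on $(\mathbf t,X)$ with $\mathbf t$ curved, and apply Lemma 7.1 to a subsequential limit. We obtain a Brownian Gibbs line ensemble of variance $\sigma^2$ whose top curve is almost surely $-\tfrac12qu^2+o(u^2)$.

Our scaling constants satisfy $\sigma^2\mathsf T=2\mathsf X^2$ and $q\mathsf T^2=2N\mathsf X$. In these units the variance is $2$ and the parabola is $-u^2$. Theorem A, applied after division by $\sqrt2$, identifies the ensemble as $\mathcal R$ plus an affine function.

The resulting law of $[\mathcal L]$ depends neither on $(\mathbf t,X)$ nor on the subsequence. Countably many windows cover the curved points, which completes the proof. ∎

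## References

1. A. Aggarwal, *Universality for lozenge tiling local statistics*, arXiv:1907.09991.
2. A. Aggarwal and J. Huang, *Edge statistics for lozenge tilings of polygons, II: Airy line ensemble*, arXiv:2108.12874.
3. A. Aggarwal and J. Huang, *Strong characterization for the Airy line ensemble*, arXiv:2308.11908.
4. *Arctic edge fluctuations of the domain-wall six-vertex model*, arXiv:2612.09921.
5. A. Giuliani, B. Renzi and F. Toninelli, *Weakly nonplanar dimers*, Probab. Math. Phys. 4 (2023).
6. I. Corwin and A. Hammond, *Brownian Gibbs property for Airy line ensembles*, Invent. Math. 195 (2014).
7. D. Denisov, W. FitzGerald and V. Wachtel, *Ordered random walks and the Airy line ensemble*, arXiv:2411.17827.
8. M. Girardeau, *Relationship between systems of impenetrable bosons and fermions in one dimension*, J. Math. Phys. 1 (1960).
9. A. Giuliani, V. Mastropietro, B. Renzi and F. Toninelli, *Rough-to-frozen transition in non-integrable dimer models*, arXiv:2611.05516. See also [5] for the rough phase of weakly non-planar models.
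10. V. Gorin, *Lectures on Random Lozenge Tilings*, Cambridge University Press, 2021.
11. A. Guionnet and O. Zeitouni, *Large deviations asymptotics for spherical integrals*, J. Funct. Anal. 188 (2002).
12. J. Huang, S. Xu and Y. Xu, *Dynamical edge universality and the Airy$_\beta$ line ensemble*, arXiv:2611.25364.
13. S. G. G. Johnston and R. Shiatis, *The integrable snake model*, arXiv:2501.15483.
14. S. Karlin and J. McGregor, *Coincidence probabilities*, Pacific J. Math. 9 (1959).
15. Y. Liao, *The Airy line ensemble at the edge of uniform alternating sign matrices*, arXiv:2609.20603.
16. A. Matytsin, *On the large-N limit of the Itzykson–Zuber integral*, Nuclear Phys. B 411 (1994).
17. R. Kenyon, A. Okounkov and S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).
18. M. Prähofer and H. Spohn, *Scale invariance of the PNG droplet and the Airy process*, J. Stat. Phys. 108 (2002).
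19. A. I. Sakhanenko, *Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed*, Trudy Inst. Mat. (Novosibirsk) 3 (1984).
20. C. Serio, *Tightness of discrete Gibbsian line ensembles*, Stochastic Process. Appl. 159 (2023).
21. A. Soshnikov, *Gaussian fluctuation for the number of particles in Airy, Bessel, sine, and other determinantal random point fields*, J. Stat. Phys. 100 (2000).
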